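# Lattice cohomology of plane graphs and Heegaard Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Némethi defined lattice cohomology for non-degenerate graphs of any signature, with cycles allowed. For trees it equals Heegaard Floer homology, by a theorem of Zemke. We prove the corresponding isomorphism for every plane graph, where the 3-manifold is obtained by surgery on the alternating chainmail link of the graph. These manifolds include the plumbed rational homology spheres, the branched double covers of almost alternating links with non-zero determinant, and large families of hyperbolic manifolds. The proof deforms the link surgery complex into a system of matrix factorizations and shows that this system is rigid.

## 1. Introduction

Némethi introduced lattice cohomology in [N1] and conjectured that it computes the Heegaard Floer homology of singularity links. In [N2] he extended the theory to non-degenerate graphs and proved a surgery exact sequence for it. He also observed that in this generality it has no evident geometric meaning.

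For trees, Ozsváth, Stipsicz and Szabó [OSS] constructed a spectral sequence from lattice homology to $HF^-$, and Zemke [Z1] proved that the two theories agree. Zemke's proof writes the surgery link as a connected sum of Hopf links. It does not apply when the graph has a cycle, and all the manifolds it covers are graph manifolds.

Let $\Gamma$ be a plane graph without loops, with vertex set $\mathcal J$ and an integer $e_v$ at each vertex. Multiple edges are allowed. Draw a counterclockwise circle around each vertex, and join the circles by a negative clasp along each edge. The result is the *alternating chainmail link* $L_\Gamma$, studied by Agol [A] following Polyak. Let $Y_\Gamma$ be the surgery on it with framings $e_v$. The linking matrix $\Lambda$ has diagonal entries $e_v$, and $-\Lambda_{uv}$ is the number of edges joining $u$ and $v$. All coefficients are in $\mathbb F=\mathbb Z/2$.

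**Theorem A.** *Assume that $\det\Lambda\neq0$. For every characteristic vector $k$, with associated spin$^c$ structure $\mathfrak s_k$, there are isomorphisms of relatively graded $\mathbb F[U]$-modules*
$$HF^-(Y_\Gamma,\mathfrak s_k)\cong\mathbb H_*(\Lambda,k),\qquad HF^+(-Y_\Gamma,\mathfrak s_k)\cong\mathbb H^*(\Lambda,k).$$

Here $HF^-$ is completed at $U$, and the right hand sides are the lattice homology and cohomology of $\Lambda$, recalled in 2.2. There is no assumption on the signature or on bad vertices. If $\Gamma$ is bipartite, reversing the basis vectors of one colour makes the off-diagonal entries non-negative. Thus Theorem A identifies the mod 2 groups of [N2] with Floer groups for every bipartite plane graph.

Ozsváth and Szabó [OS1] computed the Floer homology of the branched double cover of an alternating link from its Goeritz matrix. These covers are L-spaces. Theorem A extends the computation to covers with non-trivial reduced homology.

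**Theorem B.** *Let $K$ be a link with non-zero determinant and a connected checkerboard diagram. Assume that all crossings not adjacent to one fixed white region have the same type. Then, for one orientation of the branched double cover, its $HF^-$ is the lattice homology of the Goeritz matrix obtained by omitting that region. This applies to every almost alternating link with non-zero determinant.*

Agol proved that the large positive surgeries on $L_\Gamma$ are L-spaces. For any such *L-space link*, the link surgery formula of Manolescu and Ozsváth [MO] gives a spectral sequence as in [OSS]. The difficulty lies in its higher differentials. They vanish for two-component links [L], and plumbed L-space links are formal [BLZ]. In general, however, L-space links need not be formal [HSZ].

Our main tool removes the higher differentials on all *forest cubes* at once. These are the cubes whose directions span no cycle of the graph. The remaining terms in the statement are defined in §2.

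**Theorem C.** *Let $G$ be a connected signed plane graph with an adapted order of its edges, and let $L_G$ be a clasp link with non-degenerate framing. There is a local, degree preserving, $\mathbb F[U]$-linear chain map from the forest part of the lattice complex to the link surgery complex. It is a quasi-isomorphism on each forest cube.*

For trees this gives another proof of Zemke's theorem for rational homology spheres. We prove it in §§3–5. In §6 we map the whole lattice complex of $\Gamma$ into the forest cubes of a blow-up. Theorems A and B follow in §7.

If clasps of both signs are allowed, chainmail surgeries give all closed oriented 3-manifolds (Polyak, see [A]). We do not know whether every rational homology sphere is some $Y_\Gamma$.

## 2. Notations and preliminaries

### 2.1. Graphs and links

Let $G$ be a graph without loops, with vertex set $V$ and a sign $\varepsilon_e$ on each edge. Take disjoint oriented discs indexed by $V$, and disjoint arcs joining their boundaries according to $G$ and otherwise missing the discs. Clasp the boundaries along each arc, changing the linking number by $\varepsilon_e$. We call the result a *clasp link* $L_G$. Fix framings with non-degenerate linking matrix $\Lambda$.

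If $G$ is plane, a total order of its edges is *adapted* if at every vertex it lists the incident edges counterclockwise, starting from some corner.

### 2.2. The lattice complex

For a characteristic vector $k$ put
$$\chi(l)=-\tfrac12(l\cdot\Lambda l+k\cdot l)=\sum_e q_e(l)+\sum_v g_v(l_v),\qquad q_{uv}(l)=-\varepsilon_{uv}l_ul_v,$$
where $l\in\mathbb Z^V$ and the $g_v$ are integer valued. A cube $\sigma=(l,I)$ is the set $l+[0,1]^I\subset\mathbb R^V$. Its weight $w(\sigma)$ is the maximum of $\chi$ on its vertices. It is a *top cube* if $I=V$, and a *forest cube* if the subgraph induced on $I$ has no cycle.

The lattice complex is $\prod_\sigma\mathbb F[[U]]\,\sigma$, with
$$\partial\sigma=\sum_{\tau\text{ facet of }\sigma}U^{w(\sigma)-w(\tau)}\tau,\qquad \deg\sigma=\dim\sigma-2w(\sigma),\qquad\deg U=-2 .$$
Its homology is
$$\mathbb H_*(\Lambda,k)=\prod_m H^{lf}_*(S_m),$$
where $S_m$ is the union of the cubes of weight at most $m$, and $H^{lf}$ is locally finite homology. The lattice cohomology $\mathbb H^*=\bigoplus_mH_c^*(S_m)$ of [N2] has graded dual $\mathbb H_*$. Since $HF^+(-Y)$ and $HF^-(Y)$ are also dual, it suffices to prove the first isomorphism of Theorem A.

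A map between complexes indexed by cubes is *local* if it sends the term of $\sigma$ into the terms of the faces of $\sigma$, including $\sigma$ itself.

### 2.3. The link surgery formula

Fix a basic system of hyperboxes for $L_G$ in the sense of [MO]. All its diagrams have the same $\alpha$-curves. We use the description of the surgery formula in [Z1, §2.4] and [Z2].

The module $HF^-(S^3_\Lambda(L_G),\mathfrak s_k)$ is the homology of a relatively graded complex $\prod_\sigma C_\sigma$ with a local differential. Consider the link Floer complex over $\mathbb F[W_v,Z_v]$, where $W_v,Z_v$ count the basepoints $w_v,z_v$. Then $C_{(l,I)}$ is obtained by inverting $Z_v$ for $v\notin I$, taking the Alexander grading $s+\Lambda l$, and completing. Here $s$ is determined by $k$. We put $U_v=W_vZ_v$ and $U=U_{v_0}$ for a fixed vertex $v_0$.

The components of the differential are built from polygon counts. The map to a facet is localization at $Z_v$, or localization at $W_v$ followed by a homotopy equivalence. We need three further facts from [MO, OSS].

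* **(a)** The cubes in $l+\mathbb R^I$ form a spin$^c$ summand of the surgery complex of the sublink indexed by $I$, if that sublink has non-degenerate framing.
* **(b)** After a common shift, the homology at a vertex $l$ is $\mathbb F[[U]]$, generated in degree $-2\chi(l)$.
* **(c)** For a forest cube, $H_*(C_\sigma)\cong\mathbb F[[U]]$. Indeed, $C_\sigma$ computes a large surgery on a plumbing forest, which is an L-space.

## 3. Deforming the surgery complex

### 3.1. Systems

Associate with the monomial $U_v^bT_v^a$ the affine function $b+ax_v$. Let $R_\sigma\subset\mathbb F[U_v^{\pm1},T_v^{\pm1}:v\in V]$ be spanned by the monomials for which each of these $|V|$ functions is non-negative on $\sigma$. It is bigraded by the degree, with $\deg U_v=-2$ and $\deg T_v=0$, and by the $T$-degree in $\mathbb Z^V$.

For a top cube $(l,V)$, it is the polynomial ring in
$$W_v=T_v^{-1}U_v^{l_v+1},\qquad Z_v=T_vU_v^{-l_v}.\tag{3.1.1}$$
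Passing to the lower or upper facet in direction $v$ inverts $Z_v$ or $W_v$, respectively.

Take parameters $t_v$ with $\prod_v t_v=1$, and formal coordinates $\xi_v=t_v+1$ for $v\ne v_0$. Put
$$\Omega(t)=\sum_v(t_v+1)U_v .$$

A *system* on a subcomplex of $\mathbb R^V$ consists of modules $P_\sigma=(R_\sigma\otimes A_\sigma)[[\xi]]$ and a local operator $D$ with $D^2=\Omega$. Here $A_\sigma$ is a vector space, possibly infinite dimensional, supported in finitely many bidegrees. The components of $D$ are power series in $\xi$, whose coefficients are $R_\sigma$-linear maps of degree $-1$ and $T$-degree zero. Thus each $P_\sigma$ is a matrix factorization of $\Omega$.

Morphisms and homotopies are local maps of the same kind. An *equivalence* is a morphism of bidegree zero which, at $t=1$, is a quasi-isomorphism on each cube.

**Lemma 3.1.2.** *An equivalence is a homotopy equivalence. A complex $R_\sigma\otimes A_\sigma$ is contractible if it is acyclic modulo the non-invertible monomials.*

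*Proof.* An acyclic complex of free modules over a ring of finite global dimension is contractible. On the cone of an equivalence, let $h$ be the sum of such contractions for the individual cubes at $t=1$. Then $Dh+hD=1+\nu$, where each term of $\nu$ lowers the dimension of the cube or lies in the ideal $(\xi)$. Hence $1+\nu$ is invertible and the cone is contractible.

For the second statement, lift a contraction from the quotient. Now $\nu$ has non-invertible monomials as entries. It is nilpotent because $A_\sigma$ has only finitely many bidegrees. ∎

Call $P$ *cartesian* if, for each facet $\tau\subset\sigma$, the map $R_\tau\otimes P_\sigma\to P_\tau$ is a quasi-isomorphism at $t=1$. A factorization $N$ over a top cube $\square$ gives a cartesian system $\operatorname{Ind}N$ on the faces of $\square$. Its terms are $R_\sigma\otimes N$, shifted by the codimension, and its facet maps are the inclusions.

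**Lemma 3.1.3.** *On the faces of $\square$, a cartesian system $P$ is equivalent to $\operatorname{Ind}P_\square$.*

*Proof.* The map of complexes $\operatorname{Hom}(\operatorname{Ind}N,P)\to\operatorname{Hom}(N,P_\square)$ is onto. Filter its kernel by the target face $\tau\ne\square$. The piece for $\tau$ is $\operatorname{Hom}(N,P_\tau)$ tensored with the complex of the cubes between $\tau$ and $\square$, which is acyclic. So the identity of $P_\square$ lifts to a morphism. It is an equivalence since both systems are cartesian. ∎

### 3.2. The Floer system

Keep all Alexander gradings in 2.3, and do not complete. With the identification (3.1.1), the maps are $R_\sigma$-linear. The surgery complex is the completed part of $T$-degree zero.

Choose arcs $\lambda_v$ on the Heegaard surface joining $w_{v_0}$ to $w_v$. Count every polygon $\psi$ with the additional weight
$$\prod_{v\ne v_0}t_v^{\,\partial_\alpha\psi\cdot\lambda_v}.$$
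Orient the arcs so that the component of the complement of the $\alpha$-curves containing $w_v$ has weight $t_v$.

The weights are multiplicative, and they equal $1$ on polygons with no $\alpha$-side. In the proof of $D^2=0$, the ends of moduli spaces cancel within each homotopy class, except for boundary degenerations. For each $v$, the $\alpha$-degeneration and the $\beta$-degeneration each contribute $U_v$ [OS2]. They now contribute $t_vU_v+U_v$. We therefore obtain a cartesian system $X$ on $\mathbb R^V$. Curvature in link Floer complexes arises by the same mechanism in [Z3].

The same weights define a factorization $N(L)$ for any link with components indexed by $V$. Up to equivalence and shift it is independent of the choices:

* Changing the arcs does not change the weights of periodic domains, so it only rescales generators.
* For a move of the $\alpha$-curves, weight both $\alpha$-sides of each triangle. A bigon between the two sets of $\alpha$-curves then has weight $\prod t_v^{n_{w_v}}$. This only rescales the variables, so the top generator remains a cycle.
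* The maps for the other moves are weighted directly.

All these maps are equivalences, because they are so at $t=1$. For a top cube, $X_\square=N(L_G)$ up to shift.

## 4. Adding a clasp

### 4.1. The Hopf factorization

Let $e=uv$ be an edge. For a cube $\sigma$ in the $(x_u,x_v)$-plane, let $M_e(\sigma)$ have as a basis the integral affine functions which are at least $q_e$ on the vertices of $\sigma$. Monomials act by addition of functions. With the inclusions as face maps, this is a diagram of modules annihilated by $U_u+U_v$.

Choose a finite resolution $H_e$ by locally finite sums of free diagrams. The free diagram on a cube $\rho$ has the value $R_\sigma$ for $\sigma\subset\rho$, and zero otherwise. Such a resolution is built by descending induction on the dimension of cubes.

The complex $\operatorname{Hom}(H_e,H_e)$ has no homology in positive degrees. Hence the Shamash–Eisenbud induction [E, §7] gives maps of diagrams $d_j$ of homological degree $2j-1$, with $d_0$ the differential, such that
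$$\Big(\sum_j\varphi^jd_j\Big)^2=\varphi\,(U_u+U_v).$$
Denote the result by $H_e(\varphi)$. The same induction gives a morphism from it to any other resolution equipped with such maps. We use two cases.

On a square, $H_e(\varphi)$ is homotopy equivalent to the factorization
$$(\mathbf A,\ \varphi\operatorname{adj}\mathbf A),\qquad \mathbf A=\begin{pmatrix}Z_v&W_u\\ Z_u&W_v\end{pmatrix}.\tag{4.1.1}$$
This is for $\varepsilon_e=-1$; for $\varepsilon_e=1$, exchange $W_v$ and $Z_v$. At $\varphi=0$ it is the link Floer complex of the Hopf link of sign $\varepsilon_e$.

On a line where $x_u$ or $x_v$ is constant, $q_e$ is affine. There $H_e(\varphi)$ maps by an equivalence to the factorization
$$\theta\mapsto\varphi\,\theta',\qquad\theta'\mapsto(U_u+U_v)\,\theta.\tag{4.1.2}$$

For units $c_u,c_v$, write $H_e(\varphi;c_u,c_v)$ for the result of substituting $c_uU_u,c_vU_v$ for $U_u,U_v$. By homogeneity, rescaling the generators gives
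$$H_e(c\varphi;c_u,c_v)\cong H_e(\varphi;cc_u,cc_v)\tag{4.1.3}$$
for every unit $c$.

### 4.2. The functor $\mathcal T_e$

Orient $e$ from $u$ to $v$ and take a new parameter $z=1+\eta$. Put $t'_u=t_uz$ and $t'_v=t_vz^{-1}$, and leave the other $t$'s unchanged. Then
$$\Omega(t)+\Omega(t')=\eta\,(t_uU_u+t'_vU_v).$$
Let $E=\mathbb F[\eta^{\pm1}]/\eta\mathbb F[\eta]$, in bidegree zero. For a system $P$ define
$$\mathcal T_eP=P(t')\otimes H_e(\eta;t_u,t'_v)\otimes E .$$
Its operator is the sum of that of $H_e$ and that of $P(t')$, the latter tensored with the face maps of $H_e$. Since $\eta$ acts locally nilpotently on $E$, this is again a system. The construction is functorial and preserves homotopies.

**Lemma 4.2.1.** *On a subcomplex where $x_u$ or $x_v$ is constant, $\mathcal T_e$ is naturally equivalent to the identity, up to shift.*

*Proof.* Replace $H_e$ by (4.1.2). Then $p\mapsto p\otimes\theta\otimes1$ embeds $P$ as a subsystem. In the quotient, the component from $\theta$ to $\theta'$ is the isomorphism $\eta:E/\mathbb F\to E$. Hence the quotient is contractible. ∎

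This is a form of the exclusion of variables of Khovanov and Rozansky [KR].

### 4.3. The models

Represent the unlink on the sphere as follows. For $v\ne v_0$, take a small circle $\alpha_v$ around $w_v,z_v$, and a translate $\beta_v$ meeting it twice. Its factorization $N_0$ involves only the $U_v$ and $t_v$. Modulo the $U_v$, only the thin bigons count, and it is the Koszul complex on the $t_v+1$, $v\neq v_0$. At $t=1$ its top generator is a cycle.

Let $P^0_\sigma$ be $R_\sigma\otimes N_0$, multiplied by a monomial whose affine functions agree with the $g_v$ on the vertices of $\sigma$. The facet maps are the inclusions. For any order $e_1,\dots,e_r$ of the edges, we call
$$\mathcal M=\mathcal T_{e_1}\cdots\mathcal T_{e_r}P^0$$
a *model*. It is cartesian. Let $M(\sigma)$ be the span of the integral affine functions which are at least $\chi$ on the vertices of $\sigma$. The parts of $T$-degree zero of these modules form the lattice complex, before completion.

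**Proposition 4.3.1.** *Let $G$ be connected.*

1. *For any order and any forest cube, the homology of $\mathcal M_\sigma|_{t=1}$ is $M(\sigma)$. The facet maps induce the inclusions.*
2. *If $G$ is plane and the order is adapted, there is a local $\mathbb F[U]$-linear chain map from the forest part of the lattice complex to the $T$-degree zero part of $\mathcal M|_{t=1}$. It is a quasi-isomorphism on each cube.*

*Proof.* (1) We have
$$\mathcal M|_{t=1}=P^0(a)\otimes\bigotimes_eH_e\otimes E^{\otimes r},\qquad a_v=\prod_{e\ni v}z_e^{\pm1}.$$
As $G$ is connected, the elements $a_v+1$, $v\ne v_0$, are part of a coordinate system of $\mathbb F[[\eta_e]]$. Let $E_0\subset E^{\otimes r}$ be their common kernel. The top generator of $N_0$, tensored with $\bigotimes H_e\otimes E_0$, spans a subcomplex $Q$. The Koszul complex on the $a_v+1$ with coefficients in $E^{\otimes r}$ has homology $E_0$, located at the top generator. By Lemma 3.1.2, $Q\to\mathcal M|_{t=1}$ is a quasi-isomorphism on every cube.

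For a forest cube $(l,I)$, choose a spanning tree containing all edges within $I$. The $\eta_e$ of the remaining edges are coordinates on the locus $a=1$, and $E_0$ is the module of inverse polynomials in them. Each of these edges has an end outside $I$, so it cancels as in Lemma 4.2.1. What is left is the shifted tensor product of the resolutions $H_e(0)$ over the tree.

Let $u$ be a leaf of the tree, joined to $v$ by $e$. Any function on the at most two values of $x_v$ is affine. Hence, in $T_u$-degree $i$, the module $M_e(\sigma)$ is free of rank one over the ring of the $v$-variables. Its generator is $ix_u+\max_{x_u}(q_e-ix_u)$. Induction on leaves now shows that the tensor product resolves $M(\sigma)$. The facet maps are homogeneous localizations, so they are the inclusions.

(2) On the locus $a=1$, the $z_e$ form a circulation on a plane graph. So $z_e=y_f/y_{f'}$, where $f,f'$ are the faces to the left and right of $e$. Let $c_v$ be the variable of the face at which the order around $v$ starts, and normalize $c_{v_0}=1$.

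As the functors $\mathcal T_e$ are applied, the parameter at $v$ runs through the values $y_f/c_v$ for the successive faces around $v$. By (4.1.3), the factor of $Q$ belonging to $e=uv$ is therefore
$$H_e(y_f+y_{f'};\,c_u^{-1},c_v^{-1}).$$
The substitution $U_v\mapsto c_vU_v$ removes all the $c_v$ simultaneously and fixes $U$.

Give each coordinate $y_f+1$ homological degree $-2$. Then $E_0$ lies in non-negative degrees, and each $Q_\sigma$ is a non-negatively graded chain complex. The face maps preserve this grading. The cancellation in (1) is homogeneous, so on forest cubes the homology lies in degree zero.

The projections $Q_\sigma\to H_0(Q_\sigma)=M(\sigma)$ thus form a surjective chain map whose kernel is acyclic on every forest cube. In $T$-degree zero the target is free over $\mathbb F[U]$. Induction on the dimension of cubes gives a local section. ∎

## 5. Comparing the models with the Floer system

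Throughout this section $G$ is connected.

### 5.1. One top cube

**Proposition 5.1.1.** *Every model is equivalent to $X$ on the forest faces of each top cube.*

*Proof.* By Lemma 3.1.3, we need a morphism $\mathcal M_\square\to N(L_G)$ which becomes an equivalence over $R_\sigma$ for each forest face $\sigma$.

*Step 1: a Heegaard triple.* Let $L'$ be obtained from $L$ by adding the clasp $e=uv$. This inserts a full twist on two parallel strands. Choose a diagram $(\boldsymbol\alpha,\boldsymbol\beta)$ for $L$ whose $\alpha$-bridges on these two components are short arcs next to the twist.

We may assume that a disc in the surface contains their four basepoints and meets only one $\alpha$-curve, a circle $\alpha_0$ around $w_u,z_u$. The twist is then a Dehn twist along a curve enclosing $z_u,z_v$. Let $\boldsymbol\alpha'$ consist of the image of $\alpha_0$ and small translates of the other curves. The diagram $(\boldsymbol\alpha',\boldsymbol\beta)$ represents $L'$.

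The diagram $(\boldsymbol\alpha',\boldsymbol\alpha)$ is a connected sum. One summand is the four-generator diagram of the Hopf link. The other consists of pairs of translates; let $\Theta$ be its top generator.

Weight the $\boldsymbol\alpha'$-sides by $t$ and the $\boldsymbol\alpha$-sides by $t'$. Choose $\lambda_u,\lambda_v$ to differ by an arc in the disc, so that the two weights agree on every pair of translates. Then $CF(\boldsymbol\alpha',\boldsymbol\alpha)$ is a factorization of $\eta(t_uU_u+t_v'U_v)$.

*Step 2: the Hopf factor.* We claim that the four generators $x\times\Theta$ span a subfactorization. Use the average of the two Maslov gradings, in which $D$ and every $W_j,Z_j$ have degree $-1$. These four generators have the same degree. Replacing $i$ points of $\Theta$ by lower points lowers it by $i$.

A term of $D(x\times\Theta)$ outside their span must therefore have $i=1$ and cover no basepoint. By the Alexander gradings its Hopf component is $x$, so its domain is a thin bigon. These bigons cancel in pairs of equal weight. This proves the claim.

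By the gradings, the subfactorization is a pair $(\mathbf A',\mathbf B')$ of $2\times2$ matrices, each entry being a multiple of one prescribed variable. At $t=t'=1$ it is the Hopf complex. Hence the entries of $\mathbf A'$ are unit multiples of those in (4.1.1).

The identity $\mathbf B'\mathbf A'=\eta(t_uU_u+t_v'U_v)$ forces $\det\mathbf A'$ to be a unit multiple of $t_uU_u+t_v'U_v$. This determines $\mathbf A'$ up to rescaling rows and columns, and then it determines $\mathbf B'$. Thus the subfactorization is equivalent to $H_e(\eta;t_u,t'_v)$ on the square.

Tensor the weighted triangle map with $E$ and take the coefficient of $\eta^0$. Since $N(L')$ does not involve $\eta$, we get a morphism $\mathcal T_eN(L)\to N(L')$. Starting from the unlink and using the invariance in 3.2, we compose these to obtain $\mathcal M_\square\to N(L_G)$.

*Step 3: localization.* At a vertex of $\square$, one basepoint of each component is forgotten, and $\alpha_0$ becomes isotopic to its image. At $t=1$, the composite of the equivalence of Lemma 4.2.1 with our morphism is the triangle map for the top generator of $(\boldsymbol\alpha',\boldsymbol\alpha)$. This is a quasi-isomorphism. By 2.3(b) the degrees agree at all vertices, so our morphism has bidegree zero.

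Let $\sigma$ be a forest face. By 2.3(c), the homology of $X_\sigma|_{t=1}$ has no $U$-torsion, so it injects into its localizations. It therefore lies in the intersection of the homologies at the vertices of $\sigma$, which is $M(\sigma)$. By Proposition 4.3.1(1), the image of the model is already all of $M(\sigma)$. ∎

### 5.2. Gluing

**Theorem 5.2.1.** *Every model is equivalent to $X$ on the union of all forest cubes.*

*Proof.* For a finite box $B$ made of top cubes, let $B^\circ$ be the union of its forest cubes. Call a system on $B^\circ$ a *form* if it is equivalent to $X$ on the forest faces of each top cube. By Proposition 5.1.1, the models for all orders are forms. We show by induction on the number of top cubes that any two forms are equivalent.

For one cube this is the definition. Otherwise write $B=B_1\cup B_2$, where $B_2$ has thickness one in a direction $v$ and $F=B_1\cap B_2$ is a side of $B_2$. We prove that every equivalence of forms over $B_1^\circ$ extends over $B^\circ$.

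Order the edges so that those at $v$ come first. The model is then $\mathcal T\mathcal M'$, where $\mathcal T$ is the composite of their functors and $\mathcal M'$ involves no edge at $v$. By induction, both forms are equivalent to this model on $B_2^\circ$. So it suffices to extend, up to homotopy, every self-equivalence of $\mathcal T\mathcal M'$ from $F^\circ$ to $B_2^\circ$.

Since $x_v$ is constant on $F$, Lemma 4.2.1 shows that such a self-equivalence is homotopic to $\mathcal T(g)$, for a self-equivalence $g$ of $\mathcal M'|_{F^\circ}$. Up to shift, $\mathcal M'|_{B_2}$ is pulled back from $F$: one takes the part of $T_v$-degree zero and extends scalars. Hence $g$ extends by pull-back, and $\mathcal T(g)$ extends by functoriality.

Extending the homotopy by zero makes this extension agree exactly with the given equivalence on $F^\circ$. This completes the induction. Finally, exhaust $\mathbb R^V$ by adding one layer at a time. ∎

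Setting $t=1$, taking $T$-degree zero and applying Proposition 4.3.1(2) proves **Theorem C**. We denote the resulting map by $\Psi$.

## 6. Blowing up $\Gamma$

### 6.1. The blown-up graph

Let $\Gamma$ be as in Theorem A, and assume that it is connected. Its edge terms are $q_e=l_ul_v$. Fix $n>|\mathcal J|$.

On each edge $uv$ perform $n$ successive $(-1)$-blow-ups, always at the clasp next to $u$. This replaces the edge by a path from $v$ to $u$ with $n$ new vertices. We obtain a clasp link $L_G$ with the same surgery $Y_\Gamma$. The new vertices have valency two and no two old vertices are adjacent, so $G$ has an adapted order.

Put $\gamma(m)=m(m+1)/2$. For suitable orientations and characteristic vector, the weight function of $G$ is obtained from $\chi$ by replacing each $l_ul_v$ with $q_e^{(n)}$, where
$$q_e^{(i)}=l_ul_v+\sum_{j=1}^i\gamma(p_j-p_{j-1}-l_u),\qquad p_0=-l_v .$$
Here $p_1,\dots,p_n$ are the new coordinates. In $q_e^{(i)}$ the only mixed term involving $l_u$ is $-l_up_i$.

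**Lemma 6.1.1.** *Let $\tau$ be a cube in the $(l_u,l_v)$-plane, and let $\lambda$ be an integral affine function with $\lambda\ge l_ul_v$ on its vertices. The cubes $\rho\subset\mathbb R^n$ such that $q_e^{(n)}\le\lambda$ on the vertices of $\tau\times\rho$ form a finite contractible complex.*

*Proof.* Define $K_i\subset\mathbb R^i$ in the same way using $q_e^{(i)}$. Then $K_0$ is a point. The fibres of $K_i\to K_{i-1}$ are bounded intervals, by convexity of $\gamma$. It suffices to show that they are non-empty.

Let $\rho$ be a cube of $K_{i-1}$. The function $p_{i-1}+l_u$ takes at most three consecutive values on the vertices of $\tau\times\rho$. If it takes at most two, choose $p_i$ so that the new term vanishes.

Otherwise, let $h(l_u,p_{i-1})\le0$ be the maximum of $q_e^{(i-1)}-\lambda$ over the other variables. On this square, $h$ is an affine function minus $l_up_{i-1}$. So the sum of its values at the lowest and highest corners is at most $-1$, and one of them is negative. Choose $p_i$ so that the new term is $1$ at that corner and $0$ at the others. ∎

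### 6.2. Labelled complexes

We use a variant of the cellular resolutions of [BS]. A *labelled complex* is a based augmented chain complex in which each basis element carries an integral affine function on a fixed cube, and the differential does not increase these labels. It *resolves* a function $q$ on the vertices if all labels are at least $q$ and, for each integral affine $\lambda\geq q$, the subcomplex with labels at most $\lambda$ has the homology of a point.

The same property then holds when the inequalities are imposed only on a face: add to $\lambda$ larger and larger multiples of the affine distance from that face. By acyclic carriers, two resolutions of $q$ are homotopy equivalent through maps which do not increase labels.

We need two resolutions of $l_ul_v$ on $[0,1]^2$.

First, label a cube $\rho\subset\mathbb R^n$ of dimension less than $n$ by $\max_\rho q_e^{(n)}$. Some $p_j$ is constant on $\rho$, so this label is a function of $l_u$ plus a function of $l_v$. Hence it is affine on the vertices of the square. By Lemma 6.1.1, adding generators in degrees at least $n$ gives a resolution $P_e$.

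Second, take $S^\infty$ with two cells in each dimension, with labels
$$i+l_u,\quad i+l_v\quad\text{in dimension }2i,\qquad\quad i+1,\quad i+l_u+l_v\quad\text{in dimension }2i+1 .$$
An affine function has equal sums on the two diagonals of the square. It follows that an integral affine $\lambda\ge l_ul_v$ dominates at least one label in dimension zero. It also follows that if $\lambda$ dominates both labels in some dimension, it dominates at least one in the next. The cells it dominates thus form a disc, so this is a resolution. A $j$-cell has label $(j+1)/2$ at the centre of the square.

### 6.3. A vanishing lemma

Let $\sigma=(l,I)$ be a cube for $\Gamma$. Lift $l$ to the lattice point of $G$ at which all arguments of $\gamma$ are zero. Starting from this lift, let the old coordinates vary in $\sigma$, and let the new coordinates vary only on edges meeting $I$. Let $K(\sigma)$ be the union of the resulting cubes of weight at most $w(\sigma)$.

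**Lemma 6.3.1.** *If $I$ induces a connected subgraph and $d=|I|\ge1$, then $\widetilde H_{d-1}(K(\sigma))=0$.*

*Proof.* Translate $l$ to the origin. On the vertices of $\sigma$ we have $\chi=b+\sum l_ul_v$, where $b$ is affine and the sum is over the $r$ edges within $I$. Write $\bar\lambda$ for the value of an affine function at the centre of $\sigma$. Averaging $\chi$ over the two vertices $(0,\dots,0)$ and $(1,\dots,1)$ gives
$$w(\sigma)\ge\bar b+r/2.\tag{6.3.2}$$
This is where we use that all clasps are negative.

In degrees at most $d$, the chain complex of $K(\sigma)$ is the subcomplex of $C_*(\sigma)\otimes\bigotimes P_e$ spanned by the products $\tau\otimes(\rho_e)$ whose total label is at most $w(\sigma)$ on $\tau$. The total label includes the terms of $\chi$ not accounted for by these edges. We may replace each $P_e$ by another resolution.

An edge with only one end in $I$ resolves an affine function, so we absorb it into $b$. Choose a spanning tree on $I$, and use $S^\infty$ for the other $r-d+1$ edges. Filter by the cells $\kappa$ of the product of these spheres. On the graded piece of $\kappa$, the total label is the sum of the labels of the tree edges and an affine function $b_\kappa$. By (6.3.2),
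$$\bar b_\kappa=\bar b+\frac{r-d+1+\dim\kappa}{2}\le w(\sigma)+\frac12\qquad\text{if }\dim\kappa\le d.\tag{6.3.3}$$

Let $u$ be a leaf of the tree, joined to $v$ by $e$, and let $s$ be the coefficient of $l_u$ in $b_\kappa$. Label $C_*([0,1])\otimes P_e$ by adding $sl_u$ and maximizing over the cell of $[0,1]$. The two ends of the interval resolve the functions $0$ and $l_v+s$. These are comparable on $\{0,1\}$, so the whole complex resolves the affine function $\min(0,l_v+s)$.

We may therefore delete $u$ and $e$, replacing $sl_u$ by this function. Its central value is at most $s/2$, so the central value of $b_\kappa$ does not increase.

After all leaves are removed, we are left with a sublevel complex of an integral affine function on an interval. It is empty or contractible. By (6.3.3) and integrality, it is non-empty when $\dim\kappa\le d$.

Augmenting all factors other than the spheres is thus a quasi-isomorphism onto a subcomplex of $\prod S^\infty$ containing its $d$-skeleton. The reduced homology of that subcomplex vanishes in degree $d-1$. ∎

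**Proposition 6.3.4.** *There is a degree preserving $\mathbb F[U]$-linear chain map $c$ from the lattice complex of $\Gamma$ to the forest part of the lattice complex of $G$. It sends each vertex to its lift, and each cube $\sigma$ to a finite chain lying over $\sigma$.*

*Proof.* We construct ordinary chains $c(\sigma)$ in $K(\sigma)$, with $\partial c(\sigma)=c(\partial\sigma)$, by induction on $|I|$. After translation, $K(\sigma)$ depends only on $I$ and the numbers $\chi(l+E_v)-\chi(l)$, $v\in I$, where the $E_v$ are the basis vectors. We make choices depending only on these data.

If $I$ is connected, Lemma 6.3.1 fills the cycle $c(\partial\sigma)$.

If $I$ is disconnected, take the product of the chains already chosen for its components. No edge meets two components, so they involve disjoint sets of coordinates and their changes of weight add. The product therefore lies in $K(\sigma)$. Passing to a face in one component leaves the data of the others unchanged, so the Leibniz rule gives the required boundary.

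Finally, multiply each cube $\rho$ in $c(\sigma)$ by $U^{w(\sigma)-w(\rho)}$. These cubes have dimension less than $n$, while every cycle of $G$ has more than $n$ vertices. Hence they are forest cubes. ∎

## 7. The isomorphism theorem

### 7.1. Large framings

We use Agol's theorem [A, §3]: if every $e_v$ exceeds the valency of $v$, then $Y_\Gamma$ is an L-space. Its lattice counterpart is elementary.

**Lemma 7.1.1.** *Fix $\sigma=(l,I)$ and replace $\chi(x)$ by $\chi(x)-R\sum_{v\in I}\gamma(x_v-l_v-1)$. For $R\gg0$, the lattice complex of $l+\mathbb R^I$ has homology $\mathbb F[[U]]$. It is generated by a cycle in which $\sigma$ has coefficient $1$.*

*Proof.* Take a lattice point at sup-distance $j\ge1$ from $\sigma$, and move all its coordinates at distance $j$ one step towards $\sigma$. The new term increases by at least $Rj$, and the old function changes by $O(j)$. So the weight increases when $R$ is large. In particular its maximum is $w(\sigma)$.

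The complement of $S_m$ is covered by the open stars of the finitely many lattice points of weight greater than $m$. The simplices of the nerve are the subsets of sup-diameter at most one. Starting with the outermost points, the moves just described are simplicial maps contiguous to the identity. They retract the nerve to a simplex in $\sigma$.

Hence the complement is contractible for $m<w(\sigma)$ and empty otherwise. By Alexander duality, $H^{lf}_*(S_m)$ is zero in the first case and is generated by the fundamental cycle in the second. ∎

### 7.2. Proof of Theorem A

Both complexes satisfy a Künneth formula for disjoint unions of graphs, so we may assume that $\Gamma$ is connected. Put $f=\Psi\circ c$. It maps the lattice complex of $\Gamma$ to the surgery complex of $L_G$, whose homology is $HF^-(Y_\Gamma,\mathfrak s_k)$.

For a cube $\sigma$ of $\Gamma$, let $\widehat C_\sigma$ be the product of the terms $C_\rho$ over all cubes $\rho$ of $G$ projecting onto $\sigma$. Let
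$$f_\sigma:\mathbb F[[U]]\,\sigma\to\widehat C_\sigma$$
be the diagonal component of $f$. The filtration by $\dim\sigma$ is finite, so it suffices to prove that every $f_\sigma$ is a quasi-isomorphism. We do this by induction on $\dim\sigma$, for all non-degenerate framings and all $k$ at once.

Over a vertex $l$, all cubes of $G$ are forest cubes. By Theorem C, $\widehat C_l$ is quasi-isomorphic to their lattice complex. Its sublevel complexes are finite and contractible from level $\chi(l)$ on: project out the new coordinates one at a time, as in Lemma 6.1.1. Its homology is therefore freely generated by the lift of $l$.

Now let $\sigma=(l,I)$ have positive dimension, and choose a facet $\tau$ with $w(\tau)=w(\sigma)$. The facet map sends $[f_\sigma(\sigma)]$ to $[f_\tau(\tau)]$, which is a generator by induction. Thus
$$[f_\sigma(\sigma)]\ \text{ is not divisible by }U.\tag{7.2.1}$$
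It remains to show that $H_*(\widehat C_\sigma)\cong\mathbb F[[U]]$.

The modification of Lemma 7.1.1 raises the framings on $I$ by $R$. It preserves the Alexander gradings attached to the cubes over $\sigma$, and so it preserves $\widehat C_\sigma$. For large $R$ the framing is still non-degenerate. We may therefore make this modification and construct $f$ anew.

Restrict $f$ to the subspace $l+\mathbb R^I$. By 2.3(a), its target computes one spin$^c$ summand of the surgery on the components in $I$ together with all the new components. Blowing down gives a large surgery on the alternating chainmail link of the subgraph on $I$. By Agol's theorem, the homology of the target is $\mathbb F[[U]]$.

The same holds for the source, by Lemma 7.1.1. The image of its generator is not divisible by $U$, as one sees by projecting to $\widehat C_\sigma$ and using (7.2.1). Hence the restricted map is a quasi-isomorphism.

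By induction it is also a quasi-isomorphism on the cubes of dimension less than $|I|$. So it is one on the quotient, where it is the product of the maps $f_{\sigma'}$ over the top cubes of the subspace. In particular $H_*(\widehat C_\sigma)\cong\mathbb F[[U]]$. ∎

### 7.3. Proof of Theorem B

Remove the chosen region from the white graph of the diagram, and discard loops. The branched double cover is the surgery on the signed chainmail link of the remaining graph, with the Goeritz matrix as linking matrix; see [OS1] and [G, §3.1].

Crossings adjacent to the removed region affect only the framings. After mirroring if necessary, all remaining clasps are negative, and Theorem A applies. For an almost alternating diagram, choose a white region adjacent to the exceptional crossing. ∎

### 7.4. A consequence and two examples

**Corollary 7.4.1.** *The relatively graded module $HF^-(Y_\Gamma,\mathfrak s_k)$ is independent of the plane embedding of $\Gamma$.*

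Indeed, the lattice complex depends only on $\Lambda$ and $k$.

**Example 7.4.2.** Take two vertices with framings $-5$ and $-1$, joined by two edges. Then $\chi(a,b)=\gamma(a-1)+\gamma(b+2a-1)$ for a suitable $k$. The complex $S_0$ consists of two disjoint intervals. Blowing down gives $(-1)$-surgery on the right-handed trefoil, and we recover the two leaves of the graded root of $\Sigma(2,3,7)$.

**Example 7.4.3.** Take a triangle with framings $-n_1,-n_2,-n_3$, where $n_i\ge2$. Its link is the alternating three-chain. This link is hyperbolic, so $Y_\Gamma$ is hyperbolic for large $n_i$. With $m=l_1+l_2+l_3$ and a suitable $k$,
$$\chi(l)=\frac{m(m-3)}2+\sum_i(n_i-1)\frac{l_i(l_i-1)}2 .$$
The minimum is $-1$. It is attained at the six vertices of $[0,1]^3$ with $m=1$ or $m=2$, so $S_{-1}$ is a hexagon. Hence $HF^-(Y_\Gamma,\mathfrak s_k)$ contains a non-zero torsion class one degree above the top of its tower.
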